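\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DF}{D^\pi\mathcal{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Homological Mirror Symmetry for Enriques Surfaces\\ and Calabi--Yau Threefolds of Type K}
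\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove homological mirror symmetry for the Fukaya category of every polarized Enriques surface and of every polarized Calabi--Yau threefold with infinite fundamental group. The mirror of an Enriques surface is an Enriques surface. Six of the eight families of type K, including the Enriques Calabi--Yau threefold, are their own mirrors. For the other two, the mirror we obtain is an orbifold of type K with a Brauer class. The main step recovers the coordinate ring of a K3 surface, together with a finite group action, from the Floer cohomology of convex Lagrangian sections.
\end{abstract}

\section{Introduction}
The subject of this paper is mirror symmetry for Calabi--Yau threefolds whose fundamental group is infinite. By a Calabi--Yau threefold we mean a smooth projective threefold $X$ with $K_X\cong\OO_X$ and $H^1(\OO_X)=0$. If $\pi_1(X)$ is infinite, then $X$ is a free quotient of an abelian threefold (type A), or a free quotient $(S\times E)/G$ with $S$ a K3 surface and $E$ an elliptic curve (type K). Building on work of Oguiso and Sakurai \cite{OS}, Hashimoto and Kanazawa \cite{HK1} showed that there are six families of type A and eight of type K. The latter are distinguished by the smallest possible group $G$, which we call the Galois group of $X$.

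The family with $G=C_2$ is the Enriques Calabi--Yau threefold, which Ferrara, Harvey, Strominger and Vafa \cite{FHSV} predicted to be its own mirror. Hashimoto and Kanazawa \cite{HK2} examined all eight families from this point of view and found evidence in lattices, Yukawa couplings and special Lagrangian fibrations. Kontsevich's conjecture \cite{Ko} asks for much more, namely an equivalence between the split-closed derived Fukaya category $\DF(X,\omega)$ and the derived category of a mirror over the Novikov field $\Lambda$. Our main result provides this equivalence.

\begin{Thm}[Theorem \ref{main}]
Let $X$ be a Calabi--Yau threefold of type K with Galois group $G$, and let $\omega$ be a K\"ahler form with rational class.
\begin{enumerate}
\item If $G$ is $C_2$, $C_2\times C_2$, $D_6$, $D_8$, $D_{10}$ or $D_{12}$, there is a smooth Calabi--Yau threefold $X^\vee$ of type K over $\Lambda$, with the same Galois group, such that
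$$\DF(X,\omega)\simeq D^b(X^\vee).$$
\item If $G$ is $C_2\times C_2\times C_2$ or $C_2\times D_8$, then $\DF(X,\omega)\simeq D^b(X^\vee,\alpha)$, where $X^\vee=[(S^\vee\times E^\vee)/G]$ is a Calabi--Yau orbifold, $S^\vee$ is a K3 surface, $E^\vee$ is an elliptic curve and $\alpha$ is a Brauer class.
\end{enumerate}
\end{Thm}

The same proof applies in dimension two.

\begin{Thm}[Theorem \ref{enriques}]
For any Enriques surface $T$ and any K\"ahler form $\omega$ with rational class, there is an Enriques surface $T^\vee$ over $\Lambda$ with $\DF(T,\omega)\simeq D^b(T^\vee)$.
\end{Thm}

Among compact Calabi--Yau manifolds, Kontsevich's conjecture has been proved for elliptic curves and certain tori \cite{PZ,AS}, the quartic surface \cite{Se}, large classes of toric hypersurfaces \cite{Sh,SS1,GHHPS} and, by Hacking and Keating \cite{HaKe}, all polarized K3 surfaces. Abouzaid \cite{Ab} obtained a fully faithful mirror functor for Lagrangian fibrations without singular fibres. To our knowledge, the conjecture was not known for any Enriques surface or any threefold of type K.

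We use the theorem of Hacking and Keating, but our results are not a formal consequence of it. That theorem makes $G$ act by autoequivalences on the derived category of a K3 surface, and the difficulty is to identify the action. In fact the symplectic elements of $G$ do not act through automorphisms of that surface. They act by tensoring with characters on an orbifold $[S^\vee/\widehat H]$, and it is the covering surface $S^\vee$ that appears in $X^\vee$. This fits the observation of \cite{HK2} that the relevant lattices are in general dual over $\Q$ but not over $\Z$.

Type A is much easier, and treating it gives the following.

\begin{Thm}[Theorem \ref{all}]
For each of the fourteen families of Calabi--Yau threefolds with infinite fundamental group and each polarization, $\DF(X,\omega)$ is the derived category of a projective Calabi--Yau orbifold with a Brauer class.
\end{Thm}

Throughout, the Fukaya category is that of strictly unobstructed branes, as in \cite{Se,SS2}, and no virtual techniques are used. We do not compute the mirror map, and we do not decide whether the two exceptional families of type K also have smooth mirrors.

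\subsection*{Structure of Paper}
Section 2 fixes conventions and shows how to recognize a derived category from degree zero Floer cohomology. Section 3 constructs equivariant Lagrangian fibrations with convex sections and deduces the main theorems from Lemma \ref{key} (Key Lemma). Section 4 proves the Key Lemma. Section 5 treats type A.

\section{Fukaya Categories and Ample Sequences}

\subsection{Fukaya Categories}
The Novikov field $\Lambda$ consists of the series $\sum c_iq^{\lambda_i}$ with $c_i\in\C$, $\lambda_i\in\R$ and $\lambda_i\to\infty$. It is abstractly isomorphic to $\C$, so theorems on complex projective varieties apply over $\Lambda$. A local system is \emph{unitary} if it is defined over the valuation ring of $\Lambda$.

Let $(X,\omega)$ be a closed symplectic $2n$-manifold with a trivialization of $K_X^{\otimes2}$. A \emph{brane} is a closed graded Lagrangian $L$ with a Pin structure, a unitary local system of finite rank, and a tame almost complex structure $J_L$ such that no non-constant holomorphic disc has boundary on $L$ and no non-constant holomorphic sphere meets $L$. On an Enriques surface we use $\mathrm{Pin}^-$ structures, so that $\R\PP^2$ is allowed. Branes form a proper $A_\infty$-category, defined by classical transversality \cite[\S8]{Se}, \cite[\S5]{SS2}. Those references take $n=2$, where the condition on $J_L$ is generic. The construction is the same for all $n$, because discs cannot bubble and, for domain-dependent perturbations, spheres bubble in codimension two. We write $\DF(X)$ for the split-closed triangulated envelope and $\Hom$ for $\Hom^0$. We use the following standard facts.
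\begin{enumerate}
\item[(F1)] For two local systems on the same $(L,J_L)$, Floer cohomology is ordinary cohomology with local coefficients, and extensions of local systems give exact triangles. Graded symplectomorphisms act on the cohomological category, and Hamiltonian isotopies preserve isomorphism classes. If the grading comes from a trivialization of $K_X$, then $\DF(X)$ is $n$-Calabi--Yau. On a K3 surface, $\chi(L,L')=-L\cdot L'$.
\item[(F2)] The K\"unneth formula holds for the Floer cohomology of product branes and respects composition. Replacing $X$ by $X^-=(X,-\omega)$ gives the opposite category. If $X$ has an almost complex structure without spheres and $K_X$ is trivial, then the diagonal $\Delta\subset X^-\times X$ is a brane, and $\Hom^*(\Delta,L\times L')\cong\Hom^*(L,L')$ up to shift.
\item[(F3)] Let $p\colon\widetilde X\to X$ be a Galois covering with finite group $G$. Pulling back perturbation data gives an $A_\infty$-functor $p^*$. It identifies Floer complexes on $X$ with $G$-invariant subcomplexes on $\widetilde X$, so it is faithful on $\DF(X)$. Suppose that $N$ is a brane with $J_N$ invariant under $G$, and that $N$ covers an embedded graded Pin Lagrangian in $X$. Pushing forward the local system gives a brane $p_*N$ with $\Hom^*(p_*N,Z)=\Hom^*(N,p^*Z)$ and $p^*p_*N=\bigoplus_{g\in G}gN$.
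\end{enumerate}

\subsection{Ample Sequences}
The idea of recovering the mirror from a graded Floer ring is well known; see \cite{KS,Po,Za,GS}. We need a version that uses only cohomological data.

Let $\YY$ be the quotient stack of an integral projective Gorenstein $n$-fold by a faithful action of a finite group, and let $\alpha$ be a Brauer class on $\YY$. An \emph{ample sequence} is a sequence $V_k=V\otimes A^k$ $(k\in\Z)$ of $\alpha$-twisted vector bundles that generate the category of twisted coherent sheaves, where $A$ is pulled back from an ample line bundle on the coarse space and $\Ext^{>0}(V_j,V_k)=0$ for $j<k$.

\begin{Def}
Let $\mathcal C$ be a proper split-closed triangulated $A_\infty$-category. A \emph{model} of $(V_k)$ is a sequence of objects $K_k\in\mathcal C$ with isomorphisms $\Hom^*(K_j,K_k)\cong\Hom(V_j,V_k)$ for $j<k$ that respect composition. A \emph{point} of the model is an object $P$ with $\Hom(P,P)=\Lambda$ and the following properties.
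\begin{enumerate}
\item Each $K_k$ is a direct sum of objects $K$ with $\Hom(K,K)=\Lambda$ and $\Hom(K,P)\ne0$.
\item The module $\bigoplus_k\Hom^*(K_k,P)$ is isomorphic to $\bigoplus_k\Hom(V_k,\OO_y)$ for a smooth point $y\in\YY$ with trivial stabilizer.
\item $P$ has $n$ self-extensions whose modules are those of length two subschemes at $y$ with independent tangent directions.
\end{enumerate}
A point is \emph{geometric} if it is a brane and these extensions are extensions of local systems.
\end{Def}

\begin{Prop}\label{recon}
A model $(K_k)$ extends to a fully faithful functor $\Perf(\YY,\alpha)\to\mathcal C$, $V_k\mapsto K_k$, in each of the following cases.
\begin{enumerate}
\item[(i)] Every $Z\in\mathcal C$ with $\Hom^*(K_j,Z)=0$ for all $j\ll0$ is zero.
\item[(ii)] $\mathcal C$ is $n$-Calabi--Yau, $\YY$ has trivial dualizing sheaf, and the model has a point.
\end{enumerate}
\end{Prop}
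\begin{proof}
Let $\mathcal A$ be the directed category with objects $k\in\Z$ and morphisms $\Hom(V_j,V_k)$ for $j<k$. An $A_\infty$-category with cohomology in degree zero is formal. Hence we have functors $i\colon\Tw\mathcal A\to\mathcal C$ and $i_0\colon\Tw\mathcal A\to\Perf(\YY,\alpha)$. For $Z\in\Tw\mathcal A$,
\begin{equation}\label{tails}
\Hom^*(K_j,iZ)=\Hom^*(j,Z)=\Hom^*(V_j,i_0Z)\qquad(j\ll0).
\end{equation}
Let $\mathcal N$ be the kernel of $i_0$. Take sections of a high power of $A$ with no common zero. Tensoring $Z$ with their Koszul complex gives a morphism $Z'\to Z$ with cone in $\mathcal N$, where $Z'$ involves only indices as negative as we like. By (\ref{tails}), these morphisms are cofinal for computing $\Hom(Z,-)$ in $\Tw\mathcal A/\mathcal N$. So if $i(\mathcal N)=0$, then (\ref{tails}) shows that both $i$ and $i_0$ are fully faithful on this quotient, and the claim follows by taking split closures. In case (i), $i(\mathcal N)=0$ by (\ref{tails}).

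In case (ii), define an exact functor $F$ from $\mathcal C$ to the derived category of twisted quasi-coherent sheaves by sheafifying the $\mathcal A$-module $\hom(K_\bullet,Z)$. Then $Fi\cong i_0$ and $F(P)=\OO_y$. The map $\Hom^*(P,P)\to\Ext^*(\OO_y,\OO_y)$ is onto in degree one, hence in degree $n$.

Let $K$ be a summand of $K_k$ as in the definition. By duality there are $u\colon K\to P$ and $v\colon P\to K[n]$ such that $uv$ spans $\Hom^n(P,P)$. Then $F(uv)$ has non-zero Serre trace, and so does $F(vu)$. Thus $F$ is injective on the line $\Hom^n(K,K)$.

Let $W\to K_k$ be the image under $i$ of a Koszul morphism $Z'\to k$. Since $F$ sends the composite $W\to K$ to a split surjection, $\Hom^n(K,K)\to\Hom^n(W,K)$ is injective. Dually, $\Hom(K,W)\to\Hom(K,K)$ is onto, so $K$ is a summand of $W$. Hence every $K_k$ is split-generated by the $K_j$ with $j\ll0$, and (\ref{tails}) again gives $i(\mathcal N)=0$.
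\end{proof}

The next proof adapts the use of the diagonal in \cite{AS}. Compare also \cite{Ga}.

\begin{Prop}\label{gen}
Let $p\colon\widetilde X\to X$ and the branes $N_k$ be as in (F3). Assume that $\widetilde X$ is connected, is graded by a trivialization of $K_{\widetilde X}$, and has an almost complex structure without spheres. Assume also the following.
\begin{enumerate}
\item The objects $K_k=\bigoplus_g gN_k$ form a model, with a geometric point $P$, of an ample sequence on a smooth $\YY$ with trivial canonical bundle.
\item The objects $p_*N_k$ form a model of an ample sequence on a smooth $(X^\vee,\alpha)$.
\end{enumerate}
Then $\DF(X)\simeq D^b(X^\vee,\alpha)$.
\end{Prop}
\begin{proof}
A smooth and proper full subcategory of a proper category is admissible. In a Calabi--Yau category it is therefore an orthogonal direct summand. By Proposition \ref{recon}(ii), the $K_k$ generate such a summand $D^b(\YY)$ of $\DF(\widetilde X)$.

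By (F2) and duality, the objects $K_{-k}\times K_k$ on $\widetilde X^-\times\widetilde X$ form a model of $V_{-k}^\vee\boxtimes V_k$, and a shift of $P\times P$ is a point. So they too generate a direct summand. The diagonal is indecomposable and is not orthogonal to this summand, hence lies in it. If a brane $L$ were orthogonal to all $K_k$, then $L\times L$ would be orthogonal to $\Delta$, contradicting $\Hom^*(L,L)\neq0$. Every brane is a sum of branes that are indecomposable objects, by (F1). Thus $\DF(\widetilde X)=D^b(\YY)$.

Now let $Z\in\DF(X)$ satisfy $\Hom^*(p_*N_j,Z)=0$ for $j\ll0$. Then $\Hom^*(K_j,p^*Z)=0$ for $j\ll0$, so $p^*Z=0$ and $Z=0$. By Proposition \ref{recon}(i), $D^b(X^\vee,\alpha)$ embeds in $\DF(X)$. It is admissible and has zero orthogonal.
\end{proof}

\section{Mirror Symmetry}
Let $X=(S\times E)/G$ be of type K, and let $H\subset G$ be the subgroup acting symplectically on $S$. The aim of this section is the following pair of theorems.

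\begin{Thm}\label{main}
Let $\omega$ be a K\"ahler form on $X$ with rational class. There are a K3 surface $S^\vee$ and an elliptic curve $E^\vee$ over $\Lambda$, with actions of $G$, and a Brauer class $\alpha$ on the Calabi--Yau orbifold $X^\vee=[(S^\vee\times E^\vee)/G]$, such that $\DF(X,\omega)\simeq D^b(X^\vee,\alpha)$. If $H$ is cyclic, then $\alpha=0$ and $X^\vee$ is a smooth Calabi--Yau threefold of type K with Galois group $G$.
\end{Thm}

\begin{Thm}\label{enriques}
If $\omega$ is a K\"ahler form with rational class on an Enriques surface $T$, then $\DF(T,\omega)\simeq D^b(T^\vee)$ for an Enriques surface $T^\vee$ over $\Lambda$.
\end{Thm}

The proof has four steps.
\begin{enumerate}
\item We realize $(S,\omega)$ as an elliptic K3 surface over the real conic without points, with $H$ acting by torsion translations.
\item We construct a convex Lagrangian section that is invariant under an Enriques involution $\iota\in G$.
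\item The Key Lemma identifies the Floer ring of its multiples and their $H$-translates with the coordinate ring of a smooth K3 surface $S^\vee$.
\item We show that $\iota$ acts freely on $S^\vee$, and apply Proposition \ref{gen}.
\end{enumerate}

\subsection{Work of Hashimoto--Kanazawa and Hacking--Keating}

\begin{Thm}[{\cite[Proposition 3.3, Theorems 3.1 and 3.19]{HK1}}]\label{HK}
We have $G=H\rtimes\langle\iota\rangle$, where $\iota^2=1$ and $\iota h\iota=h^{-1}$ for $h\in H$. The group $H$ is $C_m$ $(1\le m\le6)$, $C_2\times C_2$ or $C_2\times C_4$. On $E$, the group $H$ acts faithfully by translations and $\iota$ acts by $-1$. On $S$, every element of $G\setminus H$ is an Enriques involution. Any two such actions on K3 surfaces induce the same action on $H^2$, up to an isometry and an automorphism of $G$ preserving $H$.
\end{Thm}

For a symplectic action of a finite abelian group $H$ on a K3 surface, the rank $r_H$ of the invariant lattice depends only on the abstract group \cite{Ni}.

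\begin{Thm}[{\cite[Theorem 1.2 and \S1.4]{HaKe}}]\label{HaKe}
Let $\omega$ be a K\"ahler form with rational class on a K3 surface $S$. There is a projective K3 surface $Y$ over $\Lambda$ of Picard number $19$ and a fully faithful functor $D^b(Y)\to\DF(S,\omega)$. Under it, a set of line bundles that spans the numerical Grothendieck group over $\Q$ corresponds to Lagrangian spheres.
\end{Thm}

We have rescaled $\omega$ and extended scalars from $\C((q))$. The Picard number stays $19$, because $Y$ has a degeneration of type III.

\subsection{Construction}
Special Lagrangian fibrations on these manifolds were obtained by hyperk\"ahler rotation in \cite{GW,HK2}. We need one of a particular form, for every polarization.

\begin{Prop}\label{syz}
Let $\omega$ be a $G$-invariant K\"ahler form on $S$ with rational class $\kappa$. There is another complex structure on $S$, with an elliptic fibration $\pi\colon S\to B=\PP^1$, a zero section $L_0$ and a holomorphic $2$-form $\sigma$, such that the following hold.
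\begin{enumerate}
\item $\omega=\re\sigma$, and the periods of $\im\sigma$ lie in $c\Z$ for some $c>0$.
\item $H$ acts by translation by torsion sections. The involution $\iota$ is antiholomorphic, preserves $L_0$, and covers the antipodal map of $B$.
\item The fibres are reduced. The orthogonal complement $\Theta\subset H^2(S,\Z)$ of $L_0$ and the fibre components has rank $r_H-2$.
\end{enumerate}
\end{Prop}
\begin{proof}
\emph{A model.} Let $B$ be the real conic $x_0^2+x_1^2+x_2^2=0$. Let $a_i,b_i$ be general real forms of degree $i$, and let $u,v$ be general real linear forms. Each equation below defines an elliptic K3 surface $S_0\to B$ with a group $H$ of real torsion sections.
{\small
$$
\begin{array}{|c|l|l|c|}\hline
H&\text{equation}&\text{singular fibres}&r_H\\\hline
C_1&y^2=x^3+a_4x+a_6&24I_1&22\\
C_2&y^2=x(x^2+a_2x+a_4)&8I_2+8I_1&14\\
C_3&y^2+a_1xy+a_3y=x^3&6I_3+6I_1&10\\
C_4&y^2+a_1xy+a_1a_2y=x^3+a_2x^2&4I_4+2I_2+4I_1&8\\
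C_5&y^2+(u-v)xy-u^2vy=x^3-uvx^2&4I_5+4I_1&6\\
C_6&y^2+(u-v)xy-uv(u+v)y=x^3-v(u+v)x^2&2(I_6+I_3+I_2+I_1)&6\\
C_2\times C_2&y^2=x(x-a_2)(x-b_2)&12I_2&10\\
C_2\times C_4&y^2=x(x+u^2)(x+v^2)&4I_4+4I_2&6\\\hline
\end{array}
$$}
Let $\iota$ be complex conjugation followed by the fibrewise $-1$. Let $f$ be the fibre class, $e_h$ the class of the section $h\in H$, and $U=\langle f,e_1\rangle$. Let $R\subset U^\perp$ be the root lattice of the fibres, and put $\Theta=(U\oplus R)^\perp$. The table gives $\rank\Theta=r_H-2$. Translations act trivially on $\Theta$, so
$$H^2(S_0,\Q)^H=\Theta_\Q\oplus\Q f\oplus\Q\textstyle\sum_h e_h.$$
Hence $H$ is transitive on the components of each fibre, and $e=\sum e_h+Nf$ is ample for $N\gg0$.

The Ricci-flat metric of class $e$ is $G$-invariant. Normalize the holomorphic form so that $\iota^*\sigma=\bar\sigma$, and rotate so that $\re\sigma$ becomes the K\"ahler form. Then $G$ acts holomorphically, $H$ acts symplectically, and $G\setminus H$ acts freely because $B$ has no real point. By Theorem \ref{HK} we may identify $H^2(S,\Z)$ with $H^2(S_0,\Z)$ equivariantly. Write $\Theta_\pm$ for the eigenlattices of $\iota$ in $\Theta$. Both are hyperbolic, and $\kappa\in\Theta_+$.

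\emph{Roots.} Let $R'$ be the finite root system of $(-2)$-vectors in $U^\perp$ orthogonal to $\kappa$ and $\Theta_-$. We claim that $R'\subset R$. Both eigenlattices of $\iota$ in $U^\perp$ are isometric to $U(2)\oplus E_8(-2)$, so their vectors have square in $4\Z$. For $\delta\in R'$ it follows that $\delta\cdot\iota\delta$ is even and $\iota\delta\ne\pm\delta$. Hence $\delta\cdot\iota\delta=0$. Apply this to the sum of the simple roots along a path in the Dynkin diagram. By induction on the length of the path, every irreducible component of $R'$ is orthogonal to its image under $\iota$.

Now let $x$ be the projection of $\delta\in R'$ to $\Theta_\Q$. Since $R'$ contains the roots of $R$, the vector $x$ lies in the span of the component of $\delta$, so $x\cdot\iota x=0$. Also $x\perp\Theta_-$, so $\iota x=x$. Hence $x=0$. Thus $\delta$ is an algebraic class on $S_0$ of square $-2$ orthogonal to $U$, and $\delta\in R$.

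\emph{The required period.} By local finiteness of root hyperplanes, there is $\lambda\in\Theta_-$ with $\lambda^2>0$ such that every root of $U^\perp$ orthogonal to $\kappa$ and $\lambda$ lies in $R'$. Let $S_1$ be a marked K3 surface with period $\kappa+ic\lambda$, where $c^2\lambda^2=\kappa^2$. The roots of $\mathrm{NS}(S_1)\cap U^\perp$ are those of $R$. After changing the marking by reflections and a sign, $S_1$ therefore has an elliptic fibration whose fibre components and sections $e_h$ have the same classes as on $S_0$. Translations induce the given action of $H$, and $e$ is ample. The Torelli theorem realizes $\iota$ as an antiholomorphic involution. After rotation it is an involution with the Enriques lattice, so it is free. In particular it is free on $L_0\cong B$. Thus $S_1$ has properties 1--3.

Finally, $S$ and the rotation of $S_1$ are marked K3 surfaces with K\"ahler class $\kappa$. Their periods lie in the domain of the $H$-invariant, $\iota$-anti-invariant lattice, outside the hyperplanes of the roots orthogonal to $\kappa$. Replacing $\lambda$ by $-\lambda$ if necessary, the periods lie in the same component, and we join them by a path avoiding these hyperplanes. The fine moduli space of marked K\"ahler K3 surfaces \cite[VIII.12, VIII.14]{BHPV} gives a family with a $G$-action and constant K\"ahler class. The equivariant Moser theorem identifies $(S,\omega)$ with $(S_1,\re\sigma)$.
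\end{proof}

Let $B^\circ\subset B$ be the set of regular values, with its integral affine structure. For a smooth function $u$ on an open subset of $B$, the time-one flow of $u\circ\pi$ translates the fibres and takes $L_0$ to a Lagrangian section, the \emph{graph of $du$}. A global section that is locally of this form defines a symplectomorphism of $S$, called a Lagrangian translation in \cite{HaKe}. We call the functions $u$ its \emph{potentials}. These translations commute with each other and with $H$.

We grade sections and smooth fibres so that morphisms from a section to a fibre have degree zero. We choose signs so that an intersection of $L_0$ with the graph of $du$ has degree equal to the Morse index of a potential that is critical there.

\begin{Prop}\label{convex}
There is an $\iota$-invariant Lagrangian section whose potentials are strictly convex on $B^\circ$. Near each critical value of $\pi$ it has a potential $\varepsilon|z|^2+l$, where $z$ is a holomorphic coordinate, $\varepsilon>0$, and $l$ is a smooth function that is affine for $z\neq0$.
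\end{Prop}
\begin{proof}
We start from the Hessian metric on the base \cite{Hi}. Choose an oriented basis of $H_1$ of a fibre. Let $w_j=x_j+iy_j$ $(j=1,2)$ be the integrals of $\sigma$ over chains bounding these cycles. The $x_j$ are integral affine coordinates, the $y_j$ are well defined modulo $c\Z$, and $dw_2=\tau\,dw_1$ with $\im\tau>0$. The form
$$\beta=(y_2\,dx_1-y_1\,dx_2)/c$$
is well defined modulo $\Z\,dx_1+\Z\,dx_2$ and is $\iota$-invariant. It is closed because $dw_1\wedge dw_2=0$. The Hessian of a primitive is $c^{-1}\im\tau\,|dw_1|^2>0$. This gives a convex section over $B^\circ$.

Let $z=0$ be a critical value. For a fibre $I_n$, take the first cycle to be the vanishing cycle and $z=w_1$ to be the integral over its thimble. Then $\tau=\frac{n}{2\pi i}\log z+(\text{holomorphic})$. For a fibre $II$, $III$ or $IV$, both cycles bound near the fibre. We may then take $w_j\sim c_jz^\gamma$, with $\gamma=\frac56,\frac34,\frac23$ respectively and $\im(c_2/c_1)>0$.

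Define $\beta_0$ by the formula for $\beta$, with $w_j-w_j(0)$ in place of $w_j$. Then $\beta-\beta_0=dl$, where $l$ is a multiple of $\re z$ for $I_n$ and $l=0$ otherwise. The form $\beta_0$ is single-valued and tends to $0$ with $z$, so $\beta_0=du_0$ with $u_0(0)=0$. Its value on the radial vector field is a positive constant times $(1+o(1))\im\tau\,|w_1|^2$. Hence $u_0>0$ on a small circle.

The function $|z|^2$ is strictly convex on a small punctured disc. Indeed, its affine approximation at $z$ is $\re g$, where $g'$ is a real combination of $w_1',w_2'$ and $g'(z)=2\bar z$. Its Hessian is therefore $2|dz|^2-\re(g''dz^2)$, which is positive if $|zg''/g'|<1$. For $I_n$ we have $|zg''/g'|\le|z\tau'|/\im\tau\to0$. In the other cases $|zg''/g'|\to1-\gamma$, uniformly in $g$.

Replace $u_0$ by a regularized maximum of $u_0$ and $\varepsilon(1+|z|^2)$ for small $\varepsilon$. This is strictly convex, agrees with $u_0$ near the circle, and has the required form near $0$. We make the change symmetrically at antipodal points.
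\end{proof}

Projecting the class of a section to $\Theta$ is a homomorphism. On smooth sections through the identity components of the fibres it is the connecting map to $H^1(B,j_*R^1\pi_*\Z)$, where $j\colon B^\circ\hookrightarrow B$. That group is rationally $\Theta$ \cite{CZ}, and the map is onto because the sheaf of smooth $1$-forms is fine. A section of $\omega$-area zero becomes Lagrangian after translation by a $1$-form. After a further translation by an exact form, it agrees with $L_0$ near the singular fibres.

Let $a$ be the class of the section in Proposition \ref{convex}. By convexity, the Floer cohomology of $L_0$ with the $k$-th multiple of this section lies in degree zero and has unbounded dimension $2+k^2a^2/2$. So $a^2>0$. Complete $a$ to a rational basis of $\Theta\cap\kappa^\perp$ by sections of the kind just described. We obtain a lattice $\Gamma$ of Lagrangian translations, with non-degenerate form and
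$$\rank\Gamma=r_H-3.$$
For $s\in\Gamma$, let $L_s$ be the corresponding section. The class of $hL_s$ is $e_h+s-\frac12s^2f$. The spheres $hL_s$ $(h\in H)$ are disjoint.

Call $s$ \emph{positive} if its $a$-coefficient is positive and its potentials are strictly convex on $B^\circ$. Sums of positive elements are positive, and $s+ka$ is positive for $k\gg0$. Torsion sections have affine potentials. So if $t-s$ is positive, then $L_s$ and $hL_t$ meet transversally and only in degree zero. For all $s,t$,
\begin{equation}\label{chi}
\chi(L_s,hL_t)=\tfrac12(t-s)^2+2\delta_{h,1}.
\end{equation}

\begin{Lem}\label{J}
Fix $b\in B^\circ$. There is a $G$-invariant compatible $J$ on $S$ with no holomorphic sphere, and no holomorphic disc with boundary on the fibre $F_b$ or on any $L_{ka}$.
\end{Lem}
\begin{proof}
Consider invariant $J$ that equal the original complex structure near the points with non-trivial stabilizer. They lift to the minimal resolution of $S/G$. There the images of $F_b$ and $L_{ka}$ are embedded, miss the exceptional curves, and have Maslov class zero. A sphere or disc in $S$ gives one in the resolution, and hence a simple one \cite{La}, not contained in the region where $J$ is fixed. Simple spheres and discs have expected dimensions $-2$ and $-1$, so they do not exist for generic $J$.
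\end{proof}

\subsection{Descent}
Put $\widehat H=\Hom(H,\C^\times)$. For $j<k$ define
$$\mathcal S_{jk}=\bigoplus_{h\in H}\Hom(L_{ja},hL_{ka}),$$
with the product that uses the $H$-action to make morphisms composable. This algebra is graded by $H$, so $\widehat H$ acts on it. The next lemma is proved in Section \ref{keysec}.

\begin{Lem}[Key Lemma]\label{key}
After replacing $a$ by a multiple, there are a smooth K3 surface $S^\vee$ over $\Lambda$ with a faithful symplectic action of $\widehat H$, and an ample line bundle $A$ pulled back from $S^\vee/\widehat H$, such that
$$\mathcal S_{jk}\cong H^0(S^\vee,A^{k-j})$$
compatibly with products and with $\widehat H$. Thus the objects $\bigoplus_hhL_{ka}$ form a model of the ample sequence $\Lambda[\widehat H]\otimes A^k$ on $[S^\vee/\widehat H]$. This model has a geometric point supported on $F_b$.
\end{Lem}

Choose isomorphisms $\iota L_{ka}\cong L_{ka}$ and scale them to be involutive. Then $G^\vee=\widehat H\rtimes\langle\iota\rangle\cong G$ acts on $\mathcal S$, and hence on $S^\vee$ with a linearization of each $A^k$.

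\begin{Lem}\label{free}
Every $g\in G^\vee\setminus\widehat H$ is an Enriques involution of $S^\vee$.
\end{Lem}
\begin{proof}
The involution $g$ maps the summand $h$ of $\mathcal S_{0k}$ to the summand $h^{-1}$. If $h=h^{-1}$, use Floer data pulled back from $S/\langle\iota\rangle$. Then $g$ permutes the intersection points without fixed points, up to scalars. So $g$ has trace zero on $H^0(A^k)$ for all $k>0$.

For even $k$, the linearization of $A^k$ is a square up to sign, so it is constant along the fixed locus. A non-empty fixed locus is the whole surface, a set of eight points, or a curve $C$. By the holomorphic Lefschetz formula the trace would then be, up to sign, $h^0(A^k)$, $2$, or $\frac k2A\cdot C+O(1)$ respectively. None of these vanishes for large $k$.
\end{proof}

Below we restrict $k$ to the multiples of a fixed integer whenever a line bundle has to descend to a quotient.

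\begin{proof}[Proof of Theorem \ref{enriques}]
Take $H=1$, $p\colon S\to T$ and $N_k=L_{ka}$, whose image is $\R\PP^2$. By Lemma \ref{free}, $T^\vee=S^\vee/\langle\iota\rangle$ is an Enriques surface. By (F3), $\Hom^*(p_*N_j,p_*N_k)=\mathcal S_{jk}\rtimes\langle\iota\rangle$ for $j<k$. This is also the algebra of the direct images of the $A^k$ on $T^\vee$. Proposition \ref{gen} applies by Lemmas \ref{J} and \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Moser's theorem we may assume that the pullback of $\omega$ is the sum of an invariant K\"ahler form on $S$ and a flat form on $E=\R^2/\Z^2$. Choose coordinates $(x,y)$ in which $H$ is generated by $(1/n,0)$ and $(0,1/m)$, where $n=1$ if $H$ is cyclic and $n=2$ otherwise. Put
$$\ell_k=\{y=4kx\},\qquad N_k=L_{ka}\times\ell_k.$$
The involution $\iota$ preserves $N_k$, and the translates $hN_k$ are disjoint. So the image of $N_k$ in $X$ is an embedded $\R\PP^3\#\R\PP^3$. The product of the structure in Lemma \ref{J} with a flat structure on $E$ has no spheres and no discs on $N_k$.

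By the computation of Polishchuk and Zaslow \cite{PZ}, the lines $h\ell_k$ have the Floer products of line bundles of degree $4k$ on a Tate curve, and vertical circles give points. With (F2) and the Key Lemma, this verifies the first hypothesis of Proposition \ref{gen}.

For the second, put $\mathcal E_{jk}=\bigoplus_h\Hom(\ell_j,h\ell_k)$, and let $G^\vee$ act on it as on $\mathcal S$, but with inverse characters. By (F2) and (F3),
\begin{equation}\label{inv}
\Hom^*(p_*N_j,p_*N_k)=(\mathcal S_{jk}\otimes\mathcal E_{jk})^{\widehat H}\rtimes\langle\iota\rangle\qquad(j<k).
\end{equation}
The algebra $\mathcal E$ is the Floer algebra of the direct images of the $\ell_k$ on the torus $E/H$. These are sections of $E/H\to\R/\frac1n\Z$ with local systems of rank $n$, and $\widehat H=\mu_n\times\mu_m$ acts by tensoring with local systems on $E/H$. By \cite{PZ} again, $\mathcal E$ is the algebra of a sequence $W\otimes A_E^k$ on the Tate curve $E^\vee$ mirror to $E/H$, with the following description.
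\begin{itemize}
\item The group $\mu_m$ acts by translations, $A_E$ is pulled back from $E^\vee/\mu_m$, and $\iota$ acts by inversion.
\item If $n=1$, then $W=\OO$.
\item If $n=2$, then $W=\OO\oplus\eta$ for a line bundle $\eta$ of order two. The group $\mu_2$ acts by tensoring with $\eta$, which exchanges the summands.
\end{itemize}

Thus $G^\vee$ acts on $S^\vee\times E^\vee$ and on the Azumaya algebra $\mathcal End(W)$. This defines a Brauer class $\alpha$ on $X^\vee=[(S^\vee\times E^\vee)/G^\vee]$. The bundles $A^k\boxtimes(W\otimes A_E^k)$ are twisted bundles on $[(S^\vee\times E^\vee)/\widehat H]$. They generate, because the only possible non-trivial stabilizer is $\mu_2$ and it acts on the fibres of $W$ by the regular representation. Their direct images form an ample sequence on $(X^\vee,\alpha)$ whose algebra is (\ref{inv}). Proposition \ref{gen} gives the equivalence.

By Lemma \ref{free}, $G^\vee$ preserves the holomorphic $3$-form and no holomorphic $1$-form. If $n=1$, then $\alpha=0$, the group $\widehat H$ acts freely on $E^\vee$, and the remaining elements act freely on $S^\vee$. As $G^\vee$ acts faithfully on $S^\vee$, the threefold $X^\vee$ is of type K with Galois group $G^\vee\cong G$.
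\end{proof}

\section{Key Lemma}\label{keysec}
We first embed the Floer ring in a field by evaluating on a torus fibre. We then show that this is the function field of a surface with $p_g>0$. After that, the dimensions (\ref{chi}) determine the ring.

\subsection{Preparation}
Let $P_\xi$ be a smooth fibre $F_b$ with a rank one unitary local system $\xi$ and an admissible $J$. For a section $L$, the space $\Hom^*(L,P_\xi)$ is spanned by the point $L\cap F_b$. So composition with $\theta\in\Hom(L,L')$ is multiplication by a scalar
$$\theta(\xi)=\sum_vc_v\xi^v,\qquad c_v\in\Lambda,\quad c_v\to0,$$
which counts triangles. Such series form an integral domain, and a series that vanishes for all $\xi$ is zero. The same series computes the composition for local systems of higher rank.

\begin{Lem}\label{local}
Let $D'\Subset D\subset B^\circ$ be convex affine discs and $b\in D'$. Let $L,L'$ be sections that meet transversally, only in degree zero, and not over $b$ or $\overline D\setminus D'$. Suppose that over $D$ the section $L'$ is the translate of $L$ by $du$, with $u$ strictly convex. Up to a common factor, the generator $\theta_x$ at the intersection point over $x\in B$ satisfies
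$$\theta_x(\xi)=\begin{cases}\pm q^{\,u(b)-u(x)-du(x)(b-x)}\,\xi^{du(x)}+O(q^\hbar)&(x\in D'),\\ O(q^\hbar)&(x\notin D').\end{cases}$$
Here $\hbar>0$ depends only on $L,L'$ over $\overline D\setminus D'$ and on uniform taming bounds for the almost complex structures.
\end{Lem}
\begin{proof}
A triangle that leaves $\pi^{-1}(D)$ crosses the region over the annulus, where the boundary conditions are disjoint. By monotonicity it has area at least $\hbar$. The other triangles lift to $T^*D$, with sides on a constant section, the graph of $du$ and the cotangent fibre at $b$. These three planes meet pairwise in single points, which determines the area and the holonomy.

Extend $u$ and the almost complex structures to $T^*\R^2$. Triangles of area less than $\hbar$ still lie over $D$. No breaking is possible, so the count is unchanged when we deform to a quadratic $u$ and the standard complex structure. There it is $\pm1$.
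\end{proof}

The next lemma extends an argument of Seidel \cite[\S8]{Se}.

\begin{Lem}\label{changeJ}
The isomorphism class of a section does not depend on the admissible $J$. For a fibre, given admissible $J,J'$ and $\xi$, there is $\xi'$ with $(F_b,\xi,J)\cong(F_b,\xi',J')$.
\end{Lem}
\begin{proof}
Compute the Floer complex from $(F_b,\xi,J)$ to $(F_b,\xi',J')$ with a small perfect Morse function. Rescale the generators by their actions. Then the differential is the local one, which computes $H^*(F_b;\xi'/\xi)$, plus terms of positive valuation. So the differential of the degree zero generator is a pair of power series in $\xi'/\xi-1$. Modulo positive valuation, they vanish at the origin and have invertible Jacobian. Hensel's lemma gives $\xi'$ for which this generator is closed.

In the same way we get a closed morphism from $(F_b,\xi',J')$ to some $(F_b,\xi'',J)$. The composite has leading coefficient $\pm1$, so it is non-zero. By (F1), $\xi''=\xi$ and the composite is invertible. Both objects are indecomposable, so they are isomorphic. For a sphere there is no generator of degree one, and nothing to solve.
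\end{proof}

\begin{Lem}\label{inj}
Let $L,L'$ be sections that meet transversally and only in degree zero, and let $0\ne\theta\in\Hom(L,L')$. For every $b\in B^\circ\setminus\pi(L\cap L')$ and every admissible $J$, the series $\theta(\xi)$ is non-zero.
\end{Lem}
\begin{proof}
By a small Hamiltonian isotopy, we may assume that $L\cap L'$ lies over $B^\circ$. For each intersection point $x$, choose a fibre very close to $x$. By Lemma \ref{local}, the matrix of values of the $\theta_x$ on these fibres has diagonal entries of valuation close to $0$ and other entries of valuation at least $\hbar$. It is invertible, so $\theta$ is non-zero on some fibre.

By Lemma \ref{changeJ}, the vanishing of the series does not depend on $J$. It remains to show that it is locally constant in $b$, since $B^\circ\setminus\pi(L\cap L')$ is connected. We use Fukaya's trick \cite{Fu2}. For $b'$ near $b$, choose a $C^1$-small isotopy $\psi_r$, supported near $F_b$, that preserves $L$ and $L'$ and has $\psi_1(F_b)=F_{b'}$. Transport all almost complex structures by $\psi_r$. They remain tame, and all moduli spaces are unchanged.

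In particular no bifurcation occurs for the pair $(L,L')$, and the continuation map fixes each $\theta_x$. Indeed, by Gromov compactness it does so modulo any given power of $q$ on short intervals of $r$, and continuation maps compose. By Stokes' theorem, the area of a triangle contributing to $c_v$ changes by $\pm\langle v,b'-b\rangle$ plus a constant. So each $c_v$ is multiplied by a power of $q$, and the series vanishes at $b$ exactly when it vanishes at $b'$.
\end{proof}

From now on fix a very general $b$ and a $G$-invariant $J$ as in Lemma \ref{J}.

\begin{Lem}\label{coords}
After replacing $a$ by a multiple, there are $\theta_0,\theta_1,\theta_2\in\Hom(L_0,L_a)$ such that $\theta_i/\theta_0=\xi_i+(\text{terms of positive valuation})$ for $i=1,2$. Here $\xi_1,\xi_2$ are the holonomies along a basis of $H_1(F_b)$.
\end{Lem}
\begin{proof}
Let $u$ be a potential of $a$, in affine coordinates $y$ centred at $b$. Fix a small $\delta>0$, and replace $u$ by its regularized maximum with
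$$u(0)+du(0)y+\delta+\delta\sqrt{|y|^2+\varepsilon^2}.$$
This is a Hamiltonian isotopy that preserves strict convexity and is supported over a small disc independent of $\varepsilon$. Choose $m$ so that the ball of radius $m\delta/2$ about $m\,du(0)$ contains lattice points $v$, $v+(1,0)$ and $v+(0,1)$. The gradient of $m$ times the new potential takes these values at points within $O(\varepsilon)$ of $b$. The corresponding exponents of $q$ in Lemma \ref{local} are $O(\varepsilon)$, while $\hbar$ does not depend on $\varepsilon$. Take $\varepsilon$ small and rescale the three generators.
\end{proof}

We use local systems and a spin structure pulled back from $F_b/H$, so that $P_\xi$ is $H$-equivariant. Since $H$ permutes the sections freely, we can choose their Floer data equivariantly. Let $\TT$ be the ring of series with exponents in $H_1(F_b/H)$. It is graded by $H_1(F_b/H)/H_1(F_b)\cong H$. For $t-s$ positive, Lemma \ref{inj} gives graded embeddings
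$$\bigoplus_h\Hom(L_s,hL_t)\hookrightarrow\TT$$
that turn composition into multiplication.

Let $\mathcal P$ be the category with objects $L_s$ $(s\in\Gamma)$ and morphisms $\Hom(L_s,L_t)$ for $t-s$ positive. Let $\KK\subset\operatorname{Frac}\TT$ be the field generated by the ratios of morphisms of $\mathcal P$ with the same source and target.

\begin{Lem}\label{ore}
Let $s\in\Gamma$ and $x_1,\dots,x_r\in\KK$. For $k\gg0$ there is a non-zero $\theta\in W_k(s):=\Hom(L_{-ka},L_s)$ with $x_i\theta\in W_k(s)$ for all $i$.
\end{Lem}
\begin{proof}
By (\ref{chi}), $\dim W_k(s)=a^2k^2/2+O(k)$. Consider the $x$ for which $\{\theta\in W_k(s)\mid x\theta\in W_k(s)\}$ has codimension $O(k)$. They form a field. Any non-zero morphism $L_s\to L_t$ of $\mathcal P$ embeds $W_k(s)$ in $W_k(t)$ with codimension $O(k)$. So this field does not depend on $s$ and contains all the ratios.
\end{proof}

This is the Ore condition, so $\KK$ is the field of fractions of $\mathcal P$. Thus any embedding of $\mathcal P$ in a field induces an embedding of $\KK$, and the translations $\Gamma$ act on $\KK$.

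\subsection{The Function Field}
We now use Theorem \ref{HaKe}. The subcategory $D^b(Y)$ is an orthogonal summand of $\DF(S)$. Its Euler form has rank $21$, so the spheres it contains span $\kappa^\perp$ over $\Q$. One of them therefore has non-zero Floer cohomology with $L_0$. Since $L_0$ is indecomposable, it lies in $D^b(Y)$. The same then holds for the $P_\xi$, and for all sections.

\begin{Lem}\label{pg}
$\KK$ is the function field of a smooth projective surface $\Sigma$ with $p_g(\Sigma)>0$ and $b_2(\Sigma)-\rho(\Sigma)\ge3$.
\end{Lem}
\begin{proof}
The object $P=P_\xi$ of $D^b(Y)$ is simple, has no negative self-extensions, and has $\dim\Ext^1(P,P)=2$. So it is a point of a smooth connected two-dimensional algebraic space $\mathfrak M$ of simple complexes, which carries Mukai's symplectic form \cite{Li,In}. Shrink $\mathfrak M$ so that $\Hom^*(L_0,-)$ has rank one on it. Then there is a universal complex $\mathcal U$. Each $R\Hom(L_s,\mathcal U)$ is a line bundle near $P$, so each morphism $\theta$ of $\mathcal P$ defines a germ of a function at $P$.

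The Kodaira--Spencer map identifies the Ext-algebra of the point $P\in\mathfrak M$ with $\Ext^*(P,P)$. Hence every iterated self-extension of $P$ is obtained from $\mathcal U$ by tensoring with a module of finite length. If the germ of $\theta$ vanishes, then $\theta$ acts by zero on all these objects, in particular on all unipotent thickenings of $\xi$. Then all Taylor coefficients of its series at $\xi$ vanish, and $\theta=0$ by Lemma \ref{inj}. Therefore $\KK\subset\Lambda(\mathfrak M)$. By Lemma \ref{coords} the extension is finite.

Suppose that it has degree greater than one. Then there are distinct very general points $P_1,P_2\in\mathfrak M$ over the same point of a model of $\KK$. By Lemma \ref{coords} and translation, there are $\theta_0,\theta_1,\theta_2\in\Hom(L_{-a},L_0)$ with algebraically independent ratios. By Lemma \ref{ore}, there are $\phi_0,\phi_1,\phi_2\in\Hom(L_{-ka},L_{-a})$ with the same ratios. After a linear change, $\theta_1/\theta_0$ and $\theta_2/\theta_0$ are local coordinates centred at each $P_i$. Form the twisted complex
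$$Z=\bigl[L_{-ka}\xrightarrow{(\phi_2,-\phi_1)}L_{-a}^{\oplus2}\xrightarrow{(\theta_1,\theta_2)}L_0\bigr].$$

Near $P_i$, the complex $R\Hom(Z,\mathcal U)$ is the Koszul complex of these coordinates. So $\Hom^*(Z,P_i)$ is a free $\Ext^*(P_i,P_i)$-module on one generator $u_i\colon Z\to P_i$. In particular $\Ext^2(P_i,P_i)\,u_i\ne0$. By Serre duality there is $v_i\colon P_i\to Z$ with $u_iv_i\ne0$. Thus $P_1$ and $P_2$ are summands of $Z$. As they are indecomposable and not isomorphic, so is $P_1\oplus P_2$. For $j>k$ we obtain surjections
$$\Hom(L_{-ja},L_0)\twoheadrightarrow\Hom(L_{-ja},Z)\twoheadrightarrow\Hom(L_{-ja},P_1)\oplus\Hom(L_{-ja},P_2).$$
So a ratio of elements of $\Hom(L_{-ja},L_0)$ separates $P_1$ from $P_2$, a contradiction. Hence $\KK=\Lambda(\mathfrak M)$.

Let $\Sigma$ be a smooth projective model. Extend $\mathcal U$ from a dense open subset to a complex on $\Sigma\times Y$. Its second Chern character gives a morphism of Hodge structures $H^2(Y,\Q)\to H^2(\Sigma,\Q)$. By the Atiyah class description of Mukai's form \cite{KM}, the image of the holomorphic $2$-form of $Y$ restricts to a non-zero multiple of that form. The transcendental Hodge structure of $Y$ is irreducible of rank $3$, so it embeds in that of $\Sigma$.
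\end{proof}

Rescaling the trivializations of the $\Hom(L_s,P_\xi)$ by elements of trivial degree in $\operatorname{Frac}\TT$, we regard all morphisms of $\mathcal P$ as elements of $\KK$. By Lemma \ref{ore}, after replacing $a$ by a multiple, the linear system $\Hom(L_0,L_a)$ defines a birational map.

\begin{Lem}\label{cast}
The minimal model $\widetilde M$ of $\KK$ is a K3 surface. There are a nef and big line bundle $A$ and invertible subsheaves $V_k\subset\KK$, with $V_0=\OO$ and $V_k\cong A^k$, such that $\Hom(L_{ja},L_{ka})=\Hom(V_j,V_k)$ inside $\KK$ for all $j<k$.
\end{Lem}
\begin{proof}
Put $d=a^2$ and $W_i=\Hom(L_{(i-1)a},L_{ia})$. These linear systems differ by automorphisms of $\KK$. So after resolving base points, their moving parts have the same self-intersection $\delta$.

We first show that $\delta\le d$, by a growth estimate of the kind familiar from twisted coordinate rings \cite{Rog}. Resolve $W_1,\dots,W_k$ simultaneously and take general members $C_i$. By the Hodge index theorem, $C_i\cap C_j$ consists of at least $\delta$ points for $i\ne j$. Each $W_l$ separates these points. Put $U_j=W_j\cdots W_k$ and $U_{k+1}=\Lambda$. Multiplying by the equations of $C_i$ and $C_j$ gives, for $i<j$,
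\begin{align*}
\dim U_i-\dim U_{i+1}&\ge\dim U_{i+1}|_{C_i},\\
\dim U_j|_{C_i}-\dim U_{j+1}|_{C_i}&\ge\dim U_j|_{C_i\cap C_j}\ge\min(\delta,k-j+1).
\end{align*}
Summing, $\dim U_1\ge\delta k^2/2-O(k)$. But $U_1\subset\Hom(L_0,L_{ka})$, which has dimension $dk^2/2+2$. So $\delta\le d$.

Next we use Castelnuovo's argument. Let $C=C_1$, on a resolution $\Sigma$. As $p_g>0$, we have $K_\Sigma\cdot C\ge0$, so $\OO_C(C)$ has degree $\delta\le2g(C)-2$. Clifford's theorem gives
$$d/2+1=\dim W_1-1\le h^0(\OO_C(C))\le\delta/2+1.$$
Hence equality holds throughout. Since $\OO_C(C)$ defines a birational map, it must be $K_C$, and so $K_\Sigma\cdot C=0$. By the Hodge index theorem, the minimal model $\widetilde M$ has trivial canonical bundle and $C$ is the pullback of a nef and big divisor $D$. Finally $h^0(D)=d/2+\chi(\OO)\ge d/2+2$. So $\widetilde M$ is a K3 surface, and $W_1$ is a complete base point free system on it.

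The same argument applies to every multiple of $a$. Thus $\Hom(L_{ja},L_{ka})=H^0(\OO(D_{jk}))$ with $D_{jk}$ base point free and $D_{jk}^2=(k-j)^2d$. Composition gives $D_{jk}\ge\sum_{j<i\le k}D_{i-1,i}$, so
$$(k-j)^2d=D_{jk}^2\ge\Bigl(\sum D_{i-1,i}\Bigr)^2\ge(k-j)^2d.$$
By the Hodge index theorem, $D_{jk}=\sum D_{i-1,i}$ and all the $D_{i-1,i}$ have the same class $A$.
\end{proof}

\subsection{Proof of the Key Lemma}
Let $M$ be the surface obtained from $\widetilde M$ by contracting the curves orthogonal to $A$. It has rational double points and trivial dualizing sheaf.

For very general complex $\xi$, any prescribed countable set of non-zero elements of $\TT$ is non-vanishing at $\xi$. So the inclusion $\KK\subset\operatorname{Frac}\TT$ maps the formal neighbourhood of $\xi$ to that of a smooth point $y\in M$, and identifies the module of $P_\xi$ with that of $\OO_y$. By Lemma \ref{coords} this map is \'etale. Hence $P_\xi$, with its two basic unipotent thickenings of rank two, is a geometric point of the model $(L_{ka})$. By Proposition \ref{recon}(ii) we have a fully faithful functor $i\colon\Perf(M)\to\DF(S)$.

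\medskip\noindent\emph{Step 1: Sections give reflexive sheaves.}
For $L=hL_s$, the functor $\Hom^*(i(-),L)$ has finite-dimensional values, so it is represented by an object $\DD(L)\in D^b(M)$ \cite[\S7]{Ro}. Thus
$$\Ext^*(V_k,\DD(L))=\Hom^*(L_{ka},L).$$
This lies in degree $0$ for $k\ll0$, so $\DD(L)$ is a sheaf. By duality it lies in degree $2$ for $k\gg0$, so $\DD(L)$ is reflexive.

All the spaces $\Hom(L_s,hL_t)$ with $t-s$ positive and $h$ fixed lie in one $\KK$-line $\KK_h\subset\operatorname{Frac}\TT$, because composing with a morphism of degree $h^{-1}$ lands in $\KK$. So $\DD(L)$ is a rank one subsheaf of $\KK_h$. Comparing its Hilbert polynomial with (\ref{chi}) gives
\begin{equation}\label{deg}
\DD(hL_s)\cdot A=s\cdot a.
\end{equation}
We shall use repeatedly that an inclusion of rank one reflexive sheaves of equal degree is an equality.

\medskip\noindent\emph{Step 2: We have $b_2(M)\ge r_H$.}
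An element $s\in\Gamma$ acts on $\KK$, hence on $\widetilde M$ by an automorphism $g_s$. Choose $r$ with $ra\pm s$ positive. Composition embeds $\Hom(L_s,L_{s+ka})$ in $\Hom(L_{-ra},L_{(k+r)a})$, so $(k+2r)A-k\,g_sA$ is effective for all $k>0$. Thus $A\cdot g_sA\le A^2$, and $g_sA=A$ by the Hodge index theorem. The group of automorphisms fixing $A$ is finite. So a subgroup $\Gamma'\subset\Gamma$ of finite index acts trivially on $\KK$.

Let $s,t\in\Gamma'$ and $k\gg0$. Then $\Hom(L_{s-ka},L_{s+t})$ and $\Hom(L_{-ka},L_t)$ are proportional subspaces of $\KK$. Composition with the first of these, together with (\ref{deg}), gives
$$[\DD(L_{s+t})]=[\DD(L_{s-ka})]+kA+[\DD(L_t)]$$
in the divisor class group of $M$. Comparing with the case $t=0$, we see that $s\mapsto[\DD(L_s)]$ is a homomorphism on $\Gamma'$. It is injective, because $\chi(\DD(L_s))=2+s^2/2$ and the form on $\Gamma'$ is non-degenerate. So $\rho(M)\ge r_H-3$, and Lemma \ref{pg} gives $b_2(M)\ge r_H$.

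\medskip\noindent\emph{Step 3: The covering.}
Put $\DD_h=\DD(hL_0)$, so that $\DD_1=\OO_M$. Composition and (\ref{deg}) give $\DD(hL_{ka})=\DD_hV_k$. Composition then gives $\DD_h\DD_{h'}\subset\DD_{hh'}$, and by (\ref{deg}) this is an equality on the smooth locus. Define
$$S^\vee=\operatorname{Spec}_M\bigoplus_{h\in H}\DD_h.$$
This is a normal surface with function field $\bigoplus_h\KK_h$. It is an $\widehat H$-covering of $M$, \'etale over the smooth locus. Hence it has rational double points and an $\widehat H$-invariant nowhere vanishing $2$-form. Moreover
$$H^1(\OO_{S^\vee})=\bigoplus_h\Hom^1(L_0,hL_0)=0,$$
since the torsion sections are disjoint spheres. So its minimal resolution is a K3 surface with a faithful symplectic action of $\widehat H\cong H$.

The invariant part of $H^2$ of this resolution has rank $r_H$. This rank also equals $b_2(M)$ plus the number of orbits of exceptional curves. By Step 2 there are no exceptional curves, so $S^\vee$ is smooth. Finally,
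$$\mathcal S_{jk}=\bigoplus_h\Hom(V_j,\DD_hV_k)\cong H^0(S^\vee,A^{k-j}),$$
and both products are multiplication in $\operatorname{Frac}\TT$. As before, $P_\xi$ is a geometric point for very general $\xi$. This proves the Key Lemma. \qed

\section{Calabi--Yau Threefolds of Type A}
We close with the flat case, where the fibration of the covering has no singular fibre and the Floer products are classical. For the four families with $G=C_2\times C_2$, the result is close to \cite{KS,Ab}.

By \cite[Theorem 6.1 and Proposition 6.2]{HK1}, a threefold of type A is $X=\widetilde X/G$, where $G$ is $C_2\times C_2$ or $D_8$ and
$$\widetilde X=(\R^3/\Z^3)\times(\R^3/Q),\qquad\Z^3\subset Q\subset\tfrac12\Z^3.$$
We write $(x,y)$ for the coordinates; the complex coordinates are $y_i+\tau_ix_i$. An element $g$ acts by $(x,y)\mapsto(g_0x+t_g,\,g_0y+t'_g)$, where $g_0$ is a signed permutation matrix of determinant one and $t_g\in\frac14\Z^3$. If $G=C_2\times C_2$, then $t'_g=0$ and $G$ acts freely on $\R^3/\Z^3$. Every K\"ahler class on $X$ is represented by a form $\sum\lambda_i\,dy_i\wedge dx_i$ with $\lambda_i>0$.

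\begin{Prop}\label{typeA}
For every K\"ahler form $\omega$ on $X$, we have $\DF(X,\omega)\simeq D^b([A^\vee/G],\alpha)$, where $A^\vee$ is an abelian threefold and $[A^\vee/G]$ is a Calabi--Yau orbifold. If $G=C_2\times C_2$, then $\alpha=0$ and the mirror is a smooth threefold of type A.
\end{Prop}
\begin{proof}
By Moser's theorem we may take $\omega$ flat. Put $N_k=\{y=4kx\}$, with a spin structure pulled back from a $G$-invariant one on $\R^3/\Z^3$. Its translates $gN_k=\{y=4kx+t'_g\}$ are equal or disjoint, and there are no holomorphic discs or spheres.

Triangles between these Lagrangians and the fibres $\{x=\text{const}\}$ lift to products of plane triangles, and their counts are theta functions \cite{PZ,Fu1}. So the objects $\bigoplus_ggN_k$ form a model of an ample sequence $V_k$ on the abelian threefold $A^\vee=\Hom(Q,\Lambda^\times)/\Z^3$, and a fibre is a geometric point. Here $V_k$ is the $k$-th power of an ample line bundle, tensored with a fixed sum of line bundles of degree zero.

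The group $G$ acts on the algebra of this sequence, hence on $A^\vee$ and on $\mathcal End(V_0)$. This defines $\alpha$. On $A^\vee$, the element $g$ has linear part $g_0$, and the valuation map $A^\vee\to\R^3/\Z^3$ is equivariant. Since $G$ permutes the summands of $V_k$ freely, the $V_k$ form an ample sequence on $([A^\vee/G],\alpha)$. Its algebra is the $G$-invariant subalgebra, which is the Floer algebra of the $p_*N_k$. Now apply Proposition \ref{gen}.

If $G=C_2\times C_2$, the action on $A^\vee$ is free because it is free on $\R^3/\Z^3$. Taking the spin structure from the quotient $3$-manifold makes each $N_k$ equivariant. This gives a twisted line bundle, so $\alpha=0$.
\end{proof}

Theorem \ref{main} and Proposition \ref{typeA} cover the whole classification of \cite{HK1}.

\begin{Thm}\label{all}
Let $X$ be a Calabi--Yau threefold with infinite fundamental group, and let $\omega$ be a K\"ahler form with rational class. Then $\DF(X,\omega)\simeq D^b(X^\vee,\alpha)$ for a projective Calabi--Yau orbifold $X^\vee$ over $\Lambda$ and a Brauer class $\alpha$. For ten of the fourteen families, the mirror constructed here is a smooth Calabi--Yau threefold with $\alpha=0$.
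\end{Thm}

\end{document}
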